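\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{roundslemma}[theorem]{Rounds Lemma}
\newtheorem{avlemma}[theorem]{Averaging Lemma}
\newtheorem{framelemma}[theorem]{Frame Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\KM}{\mathcal K_m(Y)}
\newcommand{\ve}{\varepsilon}
\newcommand{\hD}{\widehat D}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\dist}{dist}

\title{Nearly sharp bounds for online selections\\ in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a Banach space and let $m$ be a positive integer. Compact convex subsets of $Y$ of dimension at most $m$ are revealed one at a time, and a point must be chosen in each set before the next one appears. We prove that this can be done so that the resulting path is at most $Cm^2\log^4(2m)$ times as long as the shortest path through the same sets. The constant $C$ is absolute, and the exponent $2$ is sharp.
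\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Basic definitions and main results.}

Let $(Y,\|\cdot\|)$ be a real Banach space. For $m\ge1$, write $\KM$ for the collection of non-empty compact convex sets in $Y$ whose affine hull has dimension at most $m$. A \emph{selection} of a sequence of sets $K_1,\dots,K_t$ is a sequence $y=(y_1,\dots,y_t)$ with $y_s\in K_s$ for each $s$. Its \emph{length} is
\[
\len(y)=\sum_{s=2}^t\|y_s-y_{s-1}\|.
\]
Given a starting point $q\in Y$ and sets $K_1,\dots,K_t\in\KM$, we let $\Opt_t$ be the minimum of $\|y_1-q\|+\len(y)$ over all selections $y$.

An \emph{online selector} is a map which assigns a point $x_t\in K_t$ to each tuple $(q,K_1,\dots,K_t)$. Thus $x_t$ may depend on the past but not on the future. The selector is \emph{$\gamma$-competitive} if its successive values $x=(x_1,\dots,x_t)$ always satisfy
\begin{equation}\label{COMP}
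\|x_1-q\|+\len(x)\le\gamma\,\Opt_t .
\end{equation}
Let $\gamma(m,Y)$ be the infimum of all $\gamma$ for which such a selector exists. Note that the affine hull of $K_t$ may change at every step, so the sets need not stay in any subspace of bounded dimension.

The main theorem of this paper bounds $\gamma(m,Y)$ in terms of $m$ alone.

\begin{theorem}\label{MAIN}
There is an absolute constant $C$ such that
\[
\gamma(m,Y)\le C\,m^2\log^4(2m)
\]
for every Banach space $Y$ and every $m\ge1$.
\end{theorem}

Let us place this result among earlier ones. Fefferman and Shvartsman \cite{FS} proved a finiteness principle for Lipschitz selections of mappings from a metric space into $\KM$, with a constant that depends on $m$ and not on $Y$. Their proof combines a selection theorem on metric trees with Shvartsman's Steiner-type point \cite{Sh}. Theorem \ref{MAIN} is an online counterpart of their theorem, in the same generality.

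The online problem is known as \emph{convex body chasing}. Friedman and Linial \cite{FL} posed it and conjectured that $\gamma(d,\ell_2^d)$ is finite. Bubeck, Lee, Li and Sellke \cite{BLLS} proved the conjecture with an exponential bound. Using Steiner points, Argue, Gupta, Guruganesh and Tang \cite{AGGT} obtained the bound $Cd$, and Sellke \cite{Se} showed that $\gamma(d,Y)\le d$ whenever $\dim Y=d$. The relation with Lipschitz selection is pointed out in \cite{Se}. Recently Christianson \cite{Ch} proved the matching lower bound $cd$ for every $d$-dimensional norm.

Bounds independent of $\dim Y$ were known in two situations, by unrelated methods.
\begin{itemize}
\item For \emph{Euclidean} $Y$, Argue, Gupta and Guruganesh \cite{AGG} proved that $\gamma(m,Y)\le Cm$. They move the sets isometrically into a fixed space of dimension $2m+1$. A general Banach space has too few isometries for this.
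\item For \emph{simplices} spanned by $m+1$ point masses in a space with a transportation norm, the problem is the randomized traversal of layered graphs of width $m+1$; see Section \ref{S-SHARP}. Here Ramesh \cite{Ra} obtained the bound $Cm^{13}$, and Bubeck, Coester and Rabani \cite{BCR1} obtained $Cm^2$.
\end{itemize}
For general $m$, general convex sets and general $Y$, we know of no earlier bound depending only on $m$. Theorem \ref{MAIN} gives such a bound, and it contains the bound of \cite{BCR1} up to the logarithmic factor.

The exponent $2$ is best possible. This follows from a known lower bound for layered graphs.

\begin{theorem}[a consequence of \cite{BCR2}]\label{LOWER}
There is an absolute constant $c>0$ such that $\gamma(m,\ell_\infty)\ge c\,m^2$ for all $m\ge1$.
\end{theorem}

Thus $\sup_Y\gamma(m,Y)$ is determined up to a factor of order $\log^4(2m)$. We do not know whether this factor can be removed.

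Theorem \ref{MAIN} can also be stated as a finiteness principle for selections of bounded variation on trees. Given a tree with root $o$ and a node $u$, let $[o,u]$ be the path from $o$ to $u$.

\begin{theorem}\label{TREE}
Let $T$ be a finite tree with root $o$, let $F:T\to\KM$, and let $\beta:T\to[0,\infty)$. Suppose that for any nodes $u_0,\dots,u_m$ there are selections of $F$ along the paths $[o,u_i]$, of length at most $\beta(u_i)$ respectively, which agree at $o$. (They need not agree anywhere else.)

Then $F$ has a selection on $T$ whose length along each path $[o,u]$ is at most $C\,m^2\log^4(2m)\,\beta(u)$.
\end{theorem}

Neither the finiteness number $m+1$ nor the exponent $2$ can be lowered here; see Section \ref{S-SHARP}.

\subsection{Main ideas of the proof.}

We do not use Steiner points. We show instead that any selector, however poor, can be turned into a much better one.

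\begin{theorem}\label{BOOT}
Let $N\ge1$ and $\gamma\ge1$. Suppose that some online selector for $\KM$ satisfies \eqref{COMP} for all $t\le N$. Then there is a selector which satisfies \eqref{COMP} for all $t\le N$ with $\gamma$ replaced by
\[
C\,m^2\log^2(2m)\,\log^2(2m\gamma).
\]
\end{theorem}

The hypothesis trivially holds with $\gamma=2N$. Hence the best constant for sequences of at most $N$ sets is finite, and Theorem \ref{BOOT} then bounds it independently of $N$.

To prove Theorem \ref{BOOT} we construct, recursively, rules with an estimate of the form
\begin{equation}\label{TWO}
\len(x)\le\Gamma\len(y)+MR .
\end{equation}
Here $y$ is any selection with $\|y_1-q\|+\len(y)\le R$. Up to logarithms, $\Gamma$ is $m^2$ but $M$ is only $m$. This makes it cheap to restart a rule from a position which is known only roughly.

One level of the recursion works as follows. We cut time into \emph{rounds}. Each round has a lengthscale $D$, and it lasts while there are two selections which are much shorter than $D$ and start at least $D$ apart. If the starting points of the short selections can be covered by about $e^{k}$ small balls, we run one copy of the next level in each ball and average the results. The averaging multiplies $\Gamma$ by about $1+k/m$ and adds about $mD$ to the length.

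On the other hand, if about $e^k$ balls are really needed, then the sets $K_t$ contain large $k$-dimensional simplices. The poor selector lets us follow such a simplex online; we call it a \emph{frame}. The frame may move $\gamma$ times too much, but we only mix it into our path with a tiny weight. This allows us to ignore small errors in the $k$ directions of the frame. About $\log(m\gamma)$ levels further down, all errors are that small, so we can factor these directions out. At most $m$ directions can ever be factored out. Consequently the factors $1+k/m$ have a bounded product, and there are about $m$ levels, each adding about $m$ to $\Gamma$.

Several ingredients come from earlier work. The induction on the number of long directions is modeled on the labels and bases of \cite{FIL,FS}. The halving and doubling of lengthscales in the Rounds Lemma follows \cite[Section 2]{BLLS}; we need in addition its conclusion (R3), which loses no constant factor. The Averaging Lemma is the exponential weights method with switching costs \cite{BB}. Recursions which lose only a factor $1+\delta$ per level are familiar from metrical task systems \cite{BBBT}, and the random order in the Frame Lemma is the marking strategy of \cite{BLS}.

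\section{Rounds and averaging.}

\subsection{Selections modulo a subspace.}

Throughout Sections 2--4 we fix $Y$, $m$, $N$ and $\gamma$ as in Theorem \ref{BOOT}, and we call the selector in its hypothesis the \emph{given selector}. All sequences have at most $N$ terms. Intervals of time consist of integers, and $\len(y;J)$ is the length of the restriction of $y$ to an interval $J$. A construction is \emph{online} if whatever it does at time $t$ depends only on the data received up to time $t$. We write $B(q,r)$ for a closed ball in $Y$, and $C$ for absolute constants, which may vary from line to line.

Let $U\subset Y$ be a linear subspace of dimension at most $m$. We put
\[
|x|=\dist(x,U),
\]
and we write $\len_U$ for length with respect to this seminorm. A \emph{$U$-set} is a non-empty closed convex set $K$ with $\dim K\le m$ and $K+U=K$.

Suppose $y$ is a selection of $U$-sets on $[a,t]$, and $p\in Y$. By adding elements of $U$ to $y_a,y_{a+1},\dots$ in turn, we obtain a selection with
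\[
\|y_a-p\|=|y_a-p|\quad\text{and}\quad\|y_s-y_{s-1}\|=|y_s-y_{s-1}|\quad(a<s\le t).
\]
We call this operation \emph{lifting $y$ from $p$}. We say that $y$ is \emph{$(q,R)$-admissible} if
\[
|y_a-q|+\len_U(y)\le R.
\]

We will also use the standard volume estimate: in a normed space of dimension $n$, a set of diameter at most $H$ whose points are more than $\rho$ apart has at most
\begin{equation}\label{VOL}
(1+2H/\rho)^n
\end{equation}
points.

\subsection{Rounds Lemma.}

Let $0<\ve\le\frac12$ and $c_0=1200$. Suppose we are given a time $a$, a \emph{center} $z\in Y$ and a \emph{lengthscale} $D\ge0$. A selection $\pi$ on $[a,t]$ is called \emph{cheap} if
\[
|\pi_a-z|\le9D\quad\text{and}\quad\len_U(\pi)\le\ve D.
\]
Let $\Omega_t$ be the set of initial points $\pi_a$ of cheap selections on $[a,t]$. These sets are convex, and they decrease as $t$ grows.

\begin{roundslemma}\label{ROUNDS}
Let $K_1,K_2,\dots$ be $U$-sets contained in $\{x:|x-q|\le R\}$. One can choose online times $1=a_1<a_2<\cdots$, and at each time $a_i$ a center $z_i\in K_{a_i}$ and a lengthscale $D_i\in[0,2R]$, with the following properties. Here the $i$-th round is $J_i=[a_i,a_{i+1}-1]$, cheapness in that round refers to $(a_i,z_i,D_i)$, and $z_0=q$.

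{\rm(R1)} If $D_i=0$, then $J_i=\{a_i\}$. If $D_i>0$ and $t\in J_i$, then $\Omega_t$ has $|\cdot|$-diameter at least $D_i$.

Furthermore, let $y$ be any selection on $[1,t]$, and let $i$ range over the rounds with $a_i\le t$. Then:

{\rm(R2)} $\sum_i\,(D_i+\|z_i-z_{i-1}\|)\le c_0\,(R+\len_U(y)/\ve)$.

{\rm(R3)} There are cheap selections $\pi^i$ on $J_i\cap[1,t]$ with $\sum_i\len_U(\pi^i)\le\len_U(y)$.
\end{roundslemma}

\begin{proof}
Each round receives a provisional lengthscale $\hD_i$, and we set
\[
D_i=\min\Big\{\hD_i,\ \max_{x\in K_{a_i}}|x-z_i|\Big\}\le 2R.
\]
We always adjust $z_i$ by an element of $U$ so that $\|z_i-z_{i-1}\|=|z_i-z_{i-1}|$. We start with any $z_1\in K_1$ and $\hD_1=2R$.

We now drop the index $i$, and use a prime for the index $i+1$. If $D=0$, let $a'=a+1$. If $D>0$, let $a'$ be the first time $t$ at which $\Omega_t$ is empty or has diameter less than $D$. Since $K_a$ is convex, $\Omega_a$ contains $z$ and a point at distance $D$ from $z$. Hence $a'>a$, and (R1) holds. We distinguish two cases.

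\emph{Shrinking case:} $D>0$, and some selection $\pi$ on $[a,a']$ satisfies $|\pi_a-z|\le8D$ and $\len_U(\pi)\le\ve D/2$. Then we put $z'=\pi_{a'}$ and $\hD'=D/2$.

\emph{Growing case:} otherwise. Then $z'$ is a point of $K_{a'}$ nearest to $z$, and $\hD'=2D+|z'-z|$.

Fix a selection $y$ on $[1,t]$. For each round put
\[
d=\len_U(y;[a,\min\{a',t\}]),\quad e=(d-\ve D)_+,\quad\Delta=|y_a-z|,\quad E=(\Delta-6D)_+ .
\]
Then $\sum_id_i=\len_U(y)$ and $E_1=0$. Consider a round with $a'\le t$. If $D'<\hD'$, then $\Delta'\le D'$ and $E'=0$. So in all cases $E'\le(\Delta'-6\hD')_+$.

In the shrinking case, let $w=|y_a-\pi_a|$. If $w\ge D$, the selection $\pi+(D/w)(y-\pi)$ starts within $9D$ of $z$, and at distance $D$ from $\pi_a\in\Omega_{a'}$. It is therefore not cheap on $[a,a']$, so $\ve D<\ve D/2+Dd/w$. This shows that
\[
w\le\max\{D,2d/\ve\}\le2D+2e/\ve.
\]
Hence $\Delta'\le w+d+\ve D/2\le3D+3e/\ve$, and
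\begin{equation}\label{SHR}
E'\le3e/\ve\qquad\text{in the shrinking case.}
\end{equation}
In the growing case we have $\Delta'\le\Delta+\ve D+e+|z'-z|$, which gives
\begin{equation}\label{GRW}
E'\le(E+e-2\hD')_+\qquad\text{in the growing case.}
\end{equation}

Let us prove (R3). Call a round \emph{far} if $\Delta>9D$; then $E>3D$. In the growing case $2\hD'\ge4D$. Thus \eqref{SHR} and \eqref{GRW} give $E'\le E+3e/\ve$ for every completed round, and $E'\le E+3e/\ve-3D$ if the round is far. Summing, and using $E>3D$ for the last round if it is far, we obtain
\begin{equation}\label{FAR}
\sum_{i\text{ far}}\ve D_i\le\sum_ie_i .
\end{equation}
If the $i$-th round is not far and $d_i\le\ve D_i$, take $\pi^i=y$. Otherwise take any cheap selection. Then $\len_U(\pi^i)\le\min\{d_i,\ve D_i\}=d_i-e_i$ unless the round is far, and $\len_U(\pi^i)\le d_i-e_i+\ve D_i$ if it is far. Together with \eqref{FAR}, this proves (R3).

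We turn to (R2). We claim that in the growing case
\begin{equation}\label{GRW2}
E'\le E+6d/\ve-\hD'/5 .
\end{equation}
Note that $\hD'\le2D+\Delta+d$, because $y_{a'}\in K_{a'}$. Suppose first that $\Delta\le8D$. Then $d\ge\ve D/2$, since otherwise $y$ would put us in the shrinking case. Hence $\hD'\le21d/\ve$, and \eqref{GRW2} follows from $E'\le E+d$. Suppose next that $\Delta>8D$. Then $E>2D$, so $\hD'\le5E+d$. The number $E+d-\hD'/5$ is therefore non-negative, and by \eqref{GRW} it is at least $E'$. This proves the claim.

By \eqref{SHR} and \eqref{GRW2}, the sum of $\hD'$ over the growing cases is at most $30\len_U(y)/\ve$. In the shrinking case $\hD'\le\hD/2$. Consequently,
\[
\sum_i\hD_i\le4R+60\len_U(y)/\ve.
\]
Finally, $D_i\le\hD_i$ and $|z_i-z_{i-1}|\le18\hD_i$ for every $i$. This proves (R2).
\end{proof}

\subsection{Averaging Lemma.}

\begin{avlemma}\label{AVER}
Let $x^1,\dots,x^n$ be sequences which are revealed online and lie in a given set of diameter at most $H$. All of them start at time $1$, and each may stop for good at any time. Let $0<\delta\le1$.

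Then, as long as one of them is running, we can choose online a convex combination $x_t$ of the running points $x^\nu_t$ so that
\[
\len(x;[1,t])\le(1+\delta)\len(x^\nu;[1,t])+2H\delta^{-1}\log n
\]
for every $\nu$ which is running at time $t$.
\end{avlemma}

\begin{proof}
Let $\alpha=\delta/H$. Put $c^\nu_t=\len(x^\nu;[1,t])$ while $x^\nu$ is running, and $c^\nu_t=\infty$ afterwards. Define
\[
Z_t=\sum_\nu e^{-\alpha c^\nu_t},\qquad w^\nu_t=e^{-\alpha c^\nu_t}/Z_t,\qquad x_t=\sum_\nu w^\nu_tx^\nu_t,\qquad\tau_t=\log(Z_{t-1}/Z_t).
\]
We have
\[
x_t-x_{t-1}=\sum_\nu w^\nu_t(x^\nu_t-x^\nu_{t-1})+\sum_\nu(w^\nu_t-w^\nu_{t-1})x^\nu_{t-1}.
\]
Summing over the indices running at time $t$, we see that $\sum w^\nu_t\exp(\alpha\|x^\nu_t-x^\nu_{t-1}\|)\le e^{\tau_t}$. By Jensen's inequality, the first sum above has norm at most $\tau_t/\alpha$. Next, $w^\nu_{t-1}\ge e^{-\tau_t}w^\nu_t$, so $\sum_\nu(w^\nu_t-w^\nu_{t-1})_+\le\tau_t$. Thus the second sum has norm at most $H\tau_t$. Therefore
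\[
\len(x;[1,t])\le(\alpha^{-1}+H)\log(Z_1/Z_t)\le(\alpha^{-1}+H)(\alpha c^\nu_t+\log n),
\]
and the lemma follows.
\end{proof}

\section{Frames.}

\subsection{Main properties of frames.}

We keep the subspace $U$ and the seminorm $|\cdot|$.

\begin{definition}
Let $k\ge1$ and $\sigma>0$. A \emph{$\sigma$-frame of order $k$} is a tuple $v=(v^0,\dots,v^k)$ of points of $Y$ such that
\begin{equation}\label{FR}
\Big|\sum_{\mu=0}^k\alpha_\mu v^\mu\Big|\ge\sigma\max_\mu|\alpha_\mu|\qquad\text{whenever}\quad\sum_{\mu=0}^k\alpha_\mu=0 .
\end{equation}
Its \emph{direction space} $V$ consists of all vectors $u+\sum\alpha_\mu v^\mu$ with $u\in U$ and $\sum\alpha_\mu=0$.
\end{definition}

Condition \eqref{FR} says that, in $Y/U$, each $v^\mu$ is at distance at least $\sigma$ from the affine hull of the other points. The following properties are immediate.

(F1) $\dim V=\dim U+k$. The coefficients $\alpha_\mu$ are linear functionals on $V$ of norm at most $1/\sigma$.

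(F2) If each point of a $\sigma$-frame is moved by at most $\rho<\sigma/(k+1)$, the result is a $(\sigma-(k+1)\rho)$-frame.

(F3) If a frame lies in a $U$-set $K$, then $\dim(K+V)=\dim K\le m$. In particular, $\dim U+k\le m$.

For a sequence of frames $v_t$ we write $V_t$ for the direction spaces, and we put $\len(v)=\sum_\mu\len(v^\mu)$.

\subsection{Frame Lemma.}

This is the only place where the given selector is used. Let $Q=170/\ve$.

\begin{framelemma}\label{FRAME}
There is a number $G$, depending only on $m,\gamma,\ve$ and satisfying $1\le G\le(m\gamma/\ve)^C$, for which the following holds.

Consider a round with initial time $a$, center $z$ and lengthscale $D>0$. Let $k\ge1$ and $\sigma=\ve D/8$. Let $J$ be an interval in this round, whose end need not be known in advance. Suppose that for each $t\in J$ the set $\Omega_t$ contains at least $4Q^{k-1}$ points whose mutual $|\cdot|$-distances exceed $3\ve D$.

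Then $\dim U+k\le m$. Moreover, there is a finite family of online rules, each of which produces for $t\in J$ a $\sigma$-frame $v_t$ of order $k$ in $K_t\cap B(z,11D)$, such that the mean value of $\len(v;J)$ over the family is at most $G\sigma$.
\end{framelemma}

\begin{proof}
\emph{Step 1: random cheap selections form a frame.} Let $t$ be the last time in $J$. Take a family of at least $4Q^{k-1}$ cheap selections on $[a,t]$ whose initial points are more than $3\ve D$ apart, and lift them from $z$. Each of them has length at most $\ve D$ and stays in $B(z,10D)$. At any time, their mutual $|\cdot|$-distances exceed $\ve D$. This family serves only for the analysis.

Choose $\pi^0,\dots,\pi^k$ from the family, independently and uniformly. We claim that for each fixed $s\in J$,
\begin{equation}\label{HALF}
(\pi^0_s,\dots,\pi^k_s)\ \text{ is a $2\sigma$-frame with probability at least }\tfrac12 .
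\end{equation}
Indeed, fix $\mu$ and condition on the other $k$ selections. Their values at time $s$ span an affine subspace $W$ of $Y/U$ with $\dim W\le k-1$. Consider the members of the family which at time $s$ are within $2\sigma=\ve D/4$ of $W$. Their nearest points in $W$ are more than $\ve D/2$ apart and form a set of diameter at most $21D$. By \eqref{VOL}, there are at most $(1+84/\ve)^{k-1}\le(Q/2)^{k-1}$ such members. Summing over $\mu$, we bound the probability of failure by $(k+1)/2^{k+1}\le\frac12$.

This proves \eqref{HALF}. By (F3), $\dim U+k\le m$.

\emph{Step 2: stages.} Put $\rho=\sigma/(3(m+1))$. We divide $J$ online into \emph{stages}. At the first time $s$ of a stage, choose a $\rho$-net in $K_s\cap B(z,10D)$ with at most $(1+40D/\rho)^m$ points. A $(k+1)$-tuple of net points is a \emph{candidate} if it is a $(5\sigma/3)$-frame. By \eqref{HALF} and (F2), candidates exist. Their number is at most
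\[
I=\big\lceil(1+40D/\rho)^{m(m+1)}\big\rceil .
\]

A net point $p$ is \emph{alive} at time $s'\ge s$ if some selection $y$ on $[s,s']$ satisfies $\|y_s-p\|+\len(y)\le2\rho$. While $p$ is alive, we apply the given selector, with starting point $p$, to the sets
\[
K_s\cap B(p,2\rho),\ K_{s+1}\cap B(p,2\rho),\ \dots
\]
It produces a selection $\xi^p$ in $B(p,2\rho)$ of length at most $2\gamma\rho$. A candidate is alive when all its points are. By (F2), the current values of its $k+1$ selections $\xi^p$ then form a $\sigma$-frame. The next stage begins at the first time when no candidate is alive.

Suppose consecutive stages begin at $s$ and $s'$. If $(\pi^0_s,\dots,\pi^k_s)$ is a $2\sigma$-frame, then the nearest net points form a candidate. That candidate is not alive at time $s'$, so some $\pi^\mu$ has length greater than $\rho$ on $[s,s']$. By \eqref{HALF}, the expectation of $\sum_\mu\len(\pi^\mu;[s,s'])$ is at least $\rho/2$. Hence the number of stages is at most
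\[
1+2(k+1)\ve D/\rho\le1+48(m+1)^2 .
\]

\emph{Step 3: the rules.} In each stage, number the candidates by distinct elements of $\{1,\dots,I\}$. Each linear order on $\{1,\dots,I\}$ defines a rule: at every time, take the first living candidate in that order, and output the current values of its selections $\xi^p$.

The stages and the lifetimes of the candidates do not depend on the order. List the candidates of a stage by decreasing lifetime. The $n$-th candidate on this list can be used only if the order puts it before the $n-1$ candidates listed earlier. This happens for a fraction $1/n$ of all orders. Thus on average at most $1+\log I$ candidates are used in each stage. Each of them contributes at most $(k+1)(2\gamma\rho+22D)$ to $\len(v)$, including the jump to it. The mean value of $\len(v;J)$ is therefore at most
\[
\big(1+48(m+1)^2\big)(1+\log I)(m+1)(2\gamma\rho+22D).
\]
We denote this quantity by $G\sigma$. Since $D/\sigma=8/\ve$ and $D/\rho=24(m+1)/\ve$, the number $G$ has the stated properties.
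\end{proof}

\section{The Main Lemma.}

\subsection{Constants and labels.}

We now fix $\ve$ and the constants which depend on it. Recall that $c_0=1200$ and $Q=170/\ve$. We put
\[
P=1+\log_2m,\qquad\ve=\frac1{100c_0P},\qquad\kappa=\frac{3c_0}\ve,\qquad\lambda=16\ve,\qquad A=49c_0 .
\]
Given an integer $L\ge2$, we put
\[
M=\frac{A\,Lm\log Q}{\ve},\qquad\eta=\frac{\ve}{12LmM},\qquad\Gamma_h=(h+1)\,e^{h/(3Lm)}\,\frac M\ve\quad(0\le h\le3Lm).
\]
The integer $L$ will be the number of levels between finding a frame and factoring it out. We take the least $L\ge2$ for which
\begin{equation}\label{LDEF}
\lambda^LG\le\eta,
\end{equation}
with $G$ as in the Frame Lemma \ref{FRAME}. Since $\lambda\le\ve^{1/2}$ and $L^2\le\ve^{-L/4}$, inequality \eqref{LDEF} holds as soon as $\ve^{-L/4}\ge12Am^2G\ve^{-2}\log Q$. Because $1/\ve\le Cm$, it follows that
\begin{equation}\label{LBD}
L\log(1/\ve)\le C\log(2m\gamma).
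\end{equation}
We also record the inequalities
\begin{equation}\label{CONST}
M\ge5\kappa\ge c_0,\qquad M\le\Gamma_h\le1/\eta,\qquad128\,\kappa\,(m+1)\,\eta\le1,
\end{equation}
which follow at once from the definitions.

A \emph{label} is a triple of non-negative integers $(j,k,\ell)$ with $j+k\le m$, such that either $k=\ell=0$, or else $k\in\{1,2,4,\dots\}$ and $\ell\le L$. Here $j$ is the number of directions already factored out, $k$ is the order of a frame which is waiting to be factored out, and $\ell$ is the number of levels it must still wait. The \emph{height} of the label is
\[
h=3L(m-j-k)+k\ell\in[0,3Lm].
\]

\subsection{Statement of the Main Lemma.}

\begin{mainlemma}\label{ML}
Let $(j,k,\ell)$ be a label of height $h$. Let $U\subset Y$ be a subspace of dimension $j$, let $q\in Y$, and let $R>0$. Suppose that $U$-sets $K_1,K_2,\dots$ are revealed one at a time. If $k\ge1$, suppose also that $\sigma>0$ is given, and that with each $K_t$ we receive a $\sigma$-frame $v_t$ of order $k$ such that $\dim(K_t+V_t)\le m$.

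Then there is an online rule which produces a point $x_t$ for as long as a $(q,R)$-admissible selection on $[1,t]$ exists. For every such selection $y$, it satisfies the following, with all lengths taken over $[1,t]$.

{\rm(A)} If $k=0$, then $x_t\in K_t\cap B(q,\kappa R)$ and
\[
\len(x)\le\Gamma_h\len_U(y)+MR.
\]

{\rm(B)} If $k\ge1$, then $x_t\in B(q,4\kappa R)$,
\[
x_t\in K_t+\big(V_t\cap B(0,4\kappa\lambda^\ell R)\big),
\]
and
\[
\len(x)\le\Gamma_h\len_U(y)+4MR\Big(1+\lambda^\ell\,\frac{\len(v)}{\eta\sigma}\Big).
\]
\end{mainlemma}

In part (B) the rule may miss $K_t$, but only by a small vector in the directions of the frame.

We argue by induction on the height. In Section \ref{S-STR} we deduce the lemma for a label $(j,k,0)$ with $k\ge1$ from the lemma for $(j+k,0,0)$, which has the same height. In Sections \ref{S-LOC} and \ref{S-FIN} we treat the labels with $k=0$ or $\ell\ge1$, using only labels of smaller height. That argument also covers the initial label $(m,0,0)$, for which it calls no other label.

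\subsection{Straightening a frame.}\label{S-STR}

Let $k\ge1$ and $\ell=0$. We may assume that $q=0$.

We divide time into \emph{epochs}. An epoch which begins at time $s$ contains those $t\ge s$ for which $\len(v;[s,t])\le\eta\sigma$. The number of epochs is at most $1+\len(v)/(\eta\sigma)$.

Consider one epoch, and put $V=V_s$. By (F1) and the Hahn--Banach theorem, the coefficient functionals of the frame $v_s$ extend to functionals $f_\mu\in Y^*$ of norm at most $1/\sigma$. Define linear operators on $Y$ by
\[
S_tx=x+\sum_{\mu=0}^kf_\mu(x)\,(v^\mu_t-v^\mu_s).
\]
Then $S_s$ is the identity, $S_tV=V_t$, and $\sum_t\|S_t-S_{t-1}\|\le\eta\le\frac14$ over the epoch. Hence the $S_t$ are invertible, with
\[
\|S_t^{-1}\|\le1+2\eta\qquad\text{and}\qquad\sum_t\|S_t^{-1}-S_{t-1}^{-1}\|\le2\eta .
\]

Let $y$ be a $(0,R)$-admissible selection, lifted from $0$. It stays in $B(0,R)$. Therefore the sets
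\[
K'_t=S_t^{-1}\big(K_t\cap B(0,R)\big)+V
\]
are non-empty. They are $V$-sets, because $S_tK'_t\subset K_t+V_t$. Let $d$ be the length of $y$ over the epoch, so that $\|y_s\|+d\le R$. The selection $y'_t=S_t^{-1}y_t$ of the sets $K'_t$ satisfies
\[
\len(y')\le(1+2\eta)d+2\eta R\le d+4\eta R.
\]
In particular, it is $(0,2R)$-admissible.

We apply part (A), with the label $(j+k,0,0)$, the subspace $V$ and the radius $2R$, to the sets $K'_t$. This gives points $x'_t\in K'_t\cap B(0,2\kappa R)$. Since $\eta\Gamma_h\le1$, they satisfy
\[
\len(x')\le\Gamma_hd+4R+2MR .
\]
We define $x_t=S_tx'_t$. Then $\|x_t\|\le\frac52\kappa R$. Moreover, $x_t$ is the sum of a point of $K_t\cap B(0,R)$ and a vector in $V_t$, and that vector has norm at most $\frac52\kappa R+R\le4\kappa R$. By \eqref{CONST}, the length of $x$ over the epoch is at most
\[
(1+\eta)\len(x')+2\eta\kappa R\le\Gamma_hd+2MR+10R\le\Gamma_hd+3MR .
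\]
The jump from one epoch to the next is at most $5\kappa R\le MR$. Summing over the epochs, we obtain (B) for $\ell=0$.

\subsection{Local selections.}\label{S-LOC}

From now on, $k=0$ or $\ell\ge1$. We replace each $K_t$ by its intersection with $\{x:|x-q|\le R\}$. This does not affect the admissible selections. We then apply the Rounds Lemma \ref{ROUNDS}. In a round with $D_i=0$ we simply output $z_i$.

Consider a round with center $z$ and lengthscale $D>0$. For $t$ in this round, let $n_t$ be the largest number of points of $\Omega_t$ whose mutual $|\cdot|$-distances exceed $3\ve D$. The numbers $n_t$ do not increase. By (R1) and the convexity of $\Omega_t$, they are at least $4$. Let $k_t$ be the largest number in $\{1,2,4,\dots\}$ with $4Q^{k_t-1}\le n_t$. Then
\begin{equation}\label{NT}
4Q^{k_t-1}\le n_t\le Q^{2k_t}.
\end{equation}
A \emph{phase} is a maximal interval of the round on which $k_t$ is constant. The Frame Lemma \ref{FRAME} gives $j+k_t\le m$. Hence a round has at most $P$ phases. (If $j=m$, it follows that all rounds have $D=0$.)

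Fix a phase $J$. Let $s$ be its first time, and put
\[
k'=k_s,\qquad k^*=\max\{k,k'\},\qquad r=4\ve D\le8\ve R .
\]
Choose $n_s$ points of $\Omega_s$ whose mutual $|\cdot|$-distances exceed $3\ve D$, and adjust them by elements of $U$ so that they lie in $B(z,9D)$. Call this set $X$. By maximality, every point of $\Omega_s$ is within $|\cdot|$-distance $3\ve D$ of $X$. Consequently, if $t\in J$ and $\pi$ is cheap up to time $t$, then
\begin{equation}\label{COVER}
\pi|_{[s,t]}\ \text{ is $(p,r)$-admissible for some }p\in X .
\end{equation}

Let $\widetilde K_t$ be the convex set in which the Main Lemma requires $x_t$ to lie. That is, $\widetilde K_t=K_t$ if $k=0$, and $\widetilde K_t=K_t+(V_t\cap B(0,4\kappa\lambda^\ell R))$ if $k\ge1$. When $k=0$, all terms below which contain $\len(v)$ are to be omitted.

\begin{lemma}[``Local Selections'']\label{LOCAL}
There is an integer $h'\in[0,h-k^*]$ with the following property. For each $p\in X$ there is an online rule which produces points
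\[
x^p_t\in\widetilde K_t\cap B(z,AD),\qquad t\in J,
\]
for as long as a $(p,r)$-admissible selection on $[s,t]$ exists. For every such selection $\pi$ we have, over $[s,t]$,
\[
\len(x^p)\le\Gamma_{h'}\len_U(\pi)+9Mr+2MR\,\lambda^\ell\,\frac{\len(v)}{\eta\sigma}.
\]
\end{lemma}

\begin{proof}
Note first that $B(p,4\kappa r)\subset B(z,AD)$, since $9D+4\kappa r=(9+48c_0)D$.

\emph{Case 1: $k'\le k$.} Then $k\ge1$, and hence $\ell\ge1$. We keep the frames $v_t$ and apply part (B) with the label $(j,k,\ell-1)$, the point $p$ and the radius $r$. This label has height $h'=h-k=h-k^*$. Since $r\le\lambda R/2$, all the assertions follow.

\emph{Case 2: $k'>k$.} We discard the frames $v_t$, if there are any, and use the label $(j,k',L)$. Let $h'$ be its height. Both $k'$ and any non-zero $k$ are powers of two, so $k\le k'/2$. Therefore
\[
h-h'=2Lk'-3Lk+k\ell\ge Lk'/2\ge k'=k^* .
\]

By \eqref{NT}, the Frame Lemma \ref{FRAME} applies on $J$ with order $k'$ and with $\sigma'=\ve D/8=r/32$. Fix one of its rules. Let $w_t$ be the resulting frames, $W_t$ their direction spaces and $b_t$ their barycenters. By (F3), we may apply part (B) with the label $(j,k',L)$, the point $p$, the radius $r$ and the frames $w_t$. We obtain points $\xi_t\in B(p,4\kappa r)$ of the form
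\[
\xi_t=\zeta_t+g_t,\qquad\zeta_t\in K_t,\quad g_t\in W_t,\quad\|g_t\|\le4\kappa\lambda^Lr .
\]

We now remove the error $g_t$. Put $\theta=1/G$, and write $g_t=u+\sum_\mu\alpha_\mu w^\mu_t$ with $u\in U$ and $\sum\alpha_\mu=0$. By (F1), \eqref{LDEF} and \eqref{CONST},
\[
|\alpha_\mu|\le128\,\kappa\lambda^L\le\theta/(m+1).
\]
Hence
\[
(1-\theta)\xi_t+\theta b_t=(1-\theta)(\zeta_t+u)+\sum_{\mu=0}^{k'}\Big(\frac\theta{k'+1}+(1-\theta)\alpha_\mu\Big)w^\mu_t
\]
is a convex combination of points of $K_t$. It also lies in $B(z,AD)$.

Let $x^p_t$ be the mean of $(1-\theta)\xi_t+\theta b_t$ over all the rules of the Frame Lemma. These points are all defined for the same values of $t$, and $x^p_t\in K_t\cap B(z,AD)$. The mean of $\len(w)$ is at most $G\sigma'$. Therefore part (B) and \eqref{LDEF} give
\[
\len(x^p)\le\Gamma_{h'}\len_U(\pi)+4Mr(1+\lambda^LG/\eta)+\theta G\sigma'\le\Gamma_{h'}\len_U(\pi)+9Mr .\qedhere
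\]
\end{proof}

\subsection{Proof of the Main Lemma: the last step.}\label{S-FIN}

In each phase we define $x_t$ by applying the Averaging Lemma \ref{AVER} to the sequences $x^p$, $p\in X$, with
\[
H=2AD\qquad\text{and}\qquad\delta=k^*/(3Lm).
\]
All these sequences are running at time $s$, because $X\subset\Omega_s$. By (R1) and \eqref{COVER}, at least one of them is running at each time of the phase. Thus $x_t$ is well defined, and $x_t\in\widetilde K_t\cap B(z,AD)$.

Let $y$ be a $(q,R)$-admissible selection on $[1,t]$. By (R2), every center chosen so far satisfies $\|z_i-q\|\le2c_0R/\ve$. Also, $AD_i\le98c_0R\le c_0R/\ve$. Hence $x_t\in B(q,\kappa R)$.

It remains to estimate $\len(x)$. Take the cheap selections $\pi^i$ from (R3). Let $J$ be a phase of the $i$-th round, cut off at time $t$. By \eqref{COVER}, $\pi^i|_J$ is $(p,r)$-admissible for some $p\in X$. By \eqref{NT} and the Averaging Lemma,
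\[
\len(x;J)\le(1+\delta)\len(x^p;J)+8AD_i\,\delta^{-1}k'\log Q\le(1+\delta)\len(x^p;J)+24\ve MD_i .
\]
Since $h'\le h-k^*$ and $k^*\ge1$, we have
\[
(1+\delta)\,\Gamma_{h'}\le h\,e^{h/(3Lm)}M/\ve\le\Gamma_h-M/\ve .
\]
Furthermore, $(1+\delta)\,9Mr\le72\ve MD_i$. Joining the first and last points of the phase to $z_i$ adds at most $2AD_i\le2\ve MD_i$. By Lemma \ref{LOCAL}, the phase together with these two segments contributes at most
\[
\Big(\Gamma_h-\frac M\ve\Big)\len_U(\pi^i;J)+100\,\ve MD_i+4MR\,\lambda^\ell\,\frac{\len(v;J)}{\eta\sigma}.
\]

We sum over all phases and add the distances between consecutive centers. A round has at most $P$ phases, $100\ve P=1/c_0$, and $M\ge c_0$. Therefore
\[
\len(x)\le\Big(\Gamma_h-\frac M\ve\Big)\sum_i\len_U(\pi^i)+\frac M{c_0}\sum_i\big(D_i+\|z_i-z_{i-1}\|\big)+4MR\,\lambda^\ell\,\frac{\len(v)}{\eta\sigma}.
\]
By (R3) and (R2), we conclude that
\[
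\len(x)\le\Gamma_h\len_U(y)+MR+4MR\,\lambda^\ell\,\frac{\len(v)}{\eta\sigma}.
\]
This gives (A) when $k=0$ and (B) when $\ell\ge1$. The Main Lemma \ref{ML} is proved.\qed

\section{Proofs of the main results.}

\begin{proof}[Proof of Theorem \ref{BOOT}]
We apply the Main Lemma \ref{ML} with the label $(0,0,0)$, so that $U=\{0\}$ and $h=3Lm$. For each $R>0$ it gives a rule which runs while $\Opt_t\le R$. That rule produces a selection in $B(q,\kappa R)$ of length at most $(\Gamma_h+M)R$.

While $\Opt_t=0$, we output $q$. Otherwise, let $R_t$ be the least number $2^n$, $n\in\mathbb Z$, with $2^n\ge\Opt_t$. We run the rule for the radius $R_t$ on $K_1,\dots,K_t$, and output its last point.

The numbers $R_t$ do not decrease. The times at which $R_t$ has a given value $R$ contribute at most $(\Gamma_h+M+2\kappa)R$ to the left side of \eqref{COMP}, including segments from and to $q$. The distinct values of $R$ used up to time $t$ add up to at most $4\Opt_t$. Thus \eqref{COMP} holds with the constant
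\[
4(\Gamma_h+M+2\kappa)\le C\,\frac{LmM}\ve\le C\,m^2P^2\big(L\log(1/\ve)\big)^2 .
\]
The theorem now follows from \eqref{LBD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Let $\gamma_N$ be the infimum of the constants with which some selector satisfies \eqref{COMP} for all $t\le N$. A point of $K_t$ nearest to $q$ is within $\Opt_t$ of $q$. Choosing such points shows that $\gamma_N\le2N$. We apply Theorem \ref{BOOT} with $\gamma=\gamma_N+1$, and find that
\[
\gamma\le C\,m^2\log^2(2m)\log^2(2m\gamma).
\]
Since $\log^2x\le C\sqrt x$ for $x\ge1$, this implies $\gamma\le(2m)^C$. Substituting back, we obtain $\gamma\le Cm^2\log^4(2m)$, with $C$ independent of $N$.

An online selector is a point of the product of the compact sets $K_t$, taken over all tuples $(q,K_1,\dots,K_t)$. By Tychonoff's theorem this product is compact. For each tuple, inequality \eqref{COMP} with the constant $Cm^2\log^4(2m)$ defines a closed subset. We have shown that any finitely many of these subsets have a common point. Hence all of them do.
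\end{proof}

\begin{proof}[Proof of Theorem \ref{TREE}]
For $u\in T$, consider the values at $o$ of the selections along $[o,u]$ of length at most $\beta(u)$. They form a convex subset of $F(o)$. By hypothesis, any $m+1$ of these subsets meet. Since $\dim F(o)\le m$, Helly's theorem gives a point $q$ common to all of them.

Put $f(o)=q$. If $[o,u]$ consists of the nodes $o,u_1,\dots,u_t=u$, let $f(u)$ be the value of the selector from Theorem \ref{MAIN} at $(q,F(u_1),\dots,F(u_t))$. For this tuple $\Opt_t\le\beta(u)$, so \eqref{COMP} is the required estimate.
\end{proof}

\section{Further results and comments.}

\subsection{Sharpness of the exponent and of the finiteness number.}\label{S-SHARP}

\begin{proof}[Proof of Theorem \ref{LOWER}]
We use the following theorem of Bubeck, Coester and Rabani \cite{BCR2}. There is an absolute constant $c>0$ such that, for every $w\ge2$, there is a metric space in which every randomized online algorithm for choosing points from sets of at most $w$ points has competitive ratio at least $cw^2$. Here the sequence of sets is fixed in advance, and the cost of the algorithm is the expected length of its path. This problem is equivalent to traversing layered graphs of width $w$.

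Take such a space for $w=m+1$, and let $Y$ be its Lipschitz-free (Arens--Eells) space. Finitely supported probability measures are points of $Y$, and the distance between two of them is the optimal transportation cost. Given sets $S_t$ of at most $m+1$ points, let $K_t\in\KM$ be the simplex of probability measures on $S_t$. Point masses embed isometrically, so $\Opt_t$ is at most the length of the shortest path through the sets $S_t$.

A $\gamma$-competitive selector chooses measures $x_t\in K_t$ online. Let a random point move according to optimal couplings of consecutive measures. At time $t$ its law is $x_t$, and its expected step is $\|x_t-x_{t-1}\|$. This is a $\gamma$-competitive randomized algorithm. Hence $\gamma(m,Y)\ge cm^2$.

Finally, $\gamma(m,Y)\le\gamma(m,\ell_\infty)$ for every $Y$. Indeed, finitely many tuples $(q,K_1,\dots,K_t)$ lie in a finite-dimensional subspace of $Y$, which embeds isometrically in $\ell_\infty$. The compactness argument from the proof of Theorem \ref{MAIN} then applies.
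\end{proof}

$\bullet$ \textbf{The exponent in Theorem \ref{TREE}.} Suppose that theorem holds in $Y$ with a constant $\Gamma$. Take finitely many sequences with starting point $q$ and $\Opt_t\le R$. Apply the theorem to the tree of their initial segments, with $F(o)=\{q\}$ and $\beta\equiv R$. By compactness, there is an online rule whose path from $q$ has length at most $\Gamma R$ while $\Opt_t\le R$. Doubling $R$ as in the proof of Theorem \ref{BOOT}, we get $\gamma(m,Y)\le8\Gamma$. Thus $\Gamma\ge cm^2/8$ for $Y=\ell_\infty$.

\medskip
$\bullet$ \textbf{The finiteness number in Theorem \ref{TREE}.} Let $\dim Y\ge m$, and let $T$ consist of a root and $m+1$ leaves. Let $F(o)$ be an $m$-dimensional simplex, assign its facets to the leaves, and put $\beta\equiv0$. Any $m$ facets have a common point, so the hypothesis holds for any $m$ nodes. No point lies in all the facets, so the conclusion fails.

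\subsection{Final remarks.}

$\bullet$ \textbf{Convex functions.} Suppose each $K_t$ comes with a continuous convex function $f_t:K_t\to[0,\infty)$, and a selection $y$ costs $\|y_1-q\|+\len(y)+\sum_tf_t(y_t)$. The bound of Theorem \ref{MAIN} remains valid, by the epigraph reduction of \cite{BLLS}. Equip $Y\times\mathbb R$ with the norm $\|y\|+\frac12|s|$, start at $(q,0)$, and replace the $t$-th set by the three sets
\[
K_t\times\{0\},\qquad\{(y,s):y\in K_t,\ f_t(y)\le s\le\max f_t\},\qquad K_t\times\{0\}.
\]
They have dimension at most $m+1$. Every selection of the $K_t$ gives a path through these sets whose length equals its cost. Conversely, the $Y$-components of the points chosen in the middle sets form a selection whose cost is at most the length of the chosen path.

\medskip
$\bullet$ \textbf{Open questions.} Two of the four logarithms in Theorem \ref{MAIN} come from the number of phases in a round, and two from the waiting time $L$. In view of \cite{BCR1}, it is natural to conjecture that $\gamma(m,Y)\le Cm^2$ for every $Y$. Also, our proof shows only that a good selector exists. It averages very many auxiliary selections and ends with a compactness argument. It would be interesting to find an efficiently computable selector with a comparable bound.

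\end{document}
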